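\documentclass[12pt, reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\nul}{\operatorname{nul}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Billiards in Riemannian manifolds]{Periodic billiard trajectories in Riemannian manifolds with convex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We extend Birkhoff's theorem on periodic billiard trajectories to Riemannian manifolds of any dimension and topology. If the boundary has a compact strictly convex component, then there are infinitely many geometrically distinct periodic trajectories. No genericity is required, and conjugate points and trapped geodesics are allowed. For a compact strictly convex table with a simply connected boundary component, the number of $n$-periodic trajectories grows at least linearly in $n$. The proofs use Morse theory of the length function on cyclic chains of chords, which we compare with Morse theory on the free loop space of the boundary.
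\end{abstract}

\maketitle

\section{\bf Introduction}

Let $M$ be a smooth Riemannian manifold with boundary, of dimension $m+1\ge 2$. A \emph{chord} of $M$ is a nonconstant geodesic segment which meets $\partial M$ exactly at its two ends, and does so transversally. An \emph{$n$-periodic billiard trajectory} is a cyclic sequence of $n$ chords, each of which is the mirror reflection of the preceding one at their common end. The dihedral group $D_n$ acts on such sequences, and we always count $D_n$-orbits. A trajectory has \emph{minimal period} $n$ if it is $n$-periodic and is not an iterate of a shorter one. Any arc of a periodic trajectory determines it up to iteration, so distinct non-iterated trajectories have distinct images.

G.D. Birkhoff \cite{Bi} proved that a strictly convex plane table has trajectories of every minimal period $n\ge 2$. Convex bodies in $\R^{m+1}$ were studied in \cite{Ba}, \cite{FT}, \cite{F}, \cite{K}, \cite{Ma}. For an odd prime $n$ and $m\ge 2$, M. Farber \cite{F} obtained a lower bound linear in $n$, and R.N. Karasev \cite{K} improved it to $(m-1)(n-1)+2$. These works regard a trajectory as a cyclic configuration of boundary points. The method carries over to Riemannian and Finsler tables in which any two points are joined by a unique geodesic, see \cite{FT}, \cite{BHTZ}. The boundary of such a table is a sphere.

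For a general Riemannian table this approach is not available. A chord is not determined by its ends, and a geodesic leaving the boundary may never return, so that even the billiard map is only partially defined. The general theorems of \cite{BG}, \cite{AM}, \cite{I} need no convexity, but they give one periodic trajectory rather than infinitely many. Our purpose is to show that strict convexity of the boundary alone forces infinitely many. As far as we know, this question was open for $m\ge 2$.

Near a compact component $X$ of $\partial M$ the metric has the form $dr^2+g_r$, where $r$ is the distance to $X$ and $g_r$ is a family of metrics on $X$. We call $X$ \emph{convex} if the form ${\rm II}=-\frac12\partial_rg_r|_{r=0}$ is positive semidefinite, and \emph{strictly convex} if it is positive definite.

\begin{theorem}\label{main}
Let $M$ be a Riemannian manifold of dimension at least $2$, and let $X$ be a compact strictly convex component of $\partial M$. Then $M$ has infinitely many geometrically distinct periodic billiard trajectories.

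More precisely, for every $s\ge 1$ there are positive integers $Q$ and $n_0$ such that for each $n\ge n_0$ coprime to $Q$ there are at least $s$ trajectories of minimal period $n$, with all reflections on $X$.
\end{theorem}

In particular, the number of trajectories of minimal period $p$ tends to infinity along the primes. The trajectories which we construct accumulate on closed geodesics of $X$. For convex Euclidean domains, the approximation of closed boundary geodesics by periodic trajectories has been studied under nondegeneracy assumptions, cf. \cite{PS}. We make no such assumptions.

Theorem \ref{main} also applies to motion in a potential $V$ with elastic reflections, at a fixed energy $E$. Suppose that $E>V$ on $X$ and that $2(E-V)\,{\rm II}+(\partial_rV)\,g_0$ is positive definite on $X$. Then $X$ is strictly convex for the Jacobi metric, which is the original metric multiplied by $E-V$. Hence there are infinitely many periodic bounce orbits of energy $E$; compare \cite{AM}.

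The next theorem is quantitative. It covers every metric with strictly convex boundary on a ball of dimension at least $3$. Denote by $P(N)$ the number of trajectories of minimal period at most $N$.

\begin{theorem}\label{growth}
Let $M$ be a compact Riemannian manifold of dimension at least $3$ with strictly convex boundary. Suppose that some component of $\partial M$ is simply connected. Then there is $c>0$ such that:

(I) for every large $n$ there are at least $cn$ distinct $D_n$-orbits of $n$-periodic billiard trajectories;

(II) for every large prime $p$ there are at least $cp$ trajectories of minimal period $p$;

(III) $P(N)\ge cN^2/\log N$ for all large $N$, and $\limsup P(N)/N^2>0$.
\end{theorem}

Let us compare this with \cite{F} and \cite{K}. For Euclidean bodies those papers treat every odd prime and give explicit constants, which we do not. Theorem \ref{growth} shows that the same order of growth holds with no condition on the interior of the table. By (III) we have $\liminf \log P(N)/\log N\ge 2$. This is the rate which Albach, Hryniewicz and Oancea \cite{Op} ask about for Hamiltonian diffeomorphisms of closed manifolds; their problem itself is not addressed here. We do not use higher-dimensional Poincar\'e--Birkhoff theorems such as \cite{MK}. They require a globally defined map and a twist condition, and according to \cite{Op} the latter has not been checked even for Euclidean tables.

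Strict convexity can be relaxed as follows.

\begin{theorem}\label{weak}
Let $M$ be a compact Riemannian manifold of dimension at least $2$ with nonempty convex boundary $X$. Suppose that no nonconstant closed geodesic of $M$ lies in $X$. Then both conclusions of Theorem \ref{main} hold.
\end{theorem}

The second conclusion fails for the round hemisphere, where all trajectories have minimal period $2$. Tables with no convex boundary component remain outside the scope of this paper; for recent progress in the plane see \cite{W}.

The proofs are based on the Morse theory of the length function on cyclic chains of $n$ paths with ends on $X$. As in \cite{FT} and \cite{F}, degenerate chains are cut off by a lower bound on the product of the $n$ lengths. Homology is taken relative to the degenerate chains, as in \cite{D}. We do not compute this homology, which depends on the topology of $M$. Instead we show that it contains the homology of the space of loops in $X$ of length at most a fixed multiple of $n$, shifted in degree by $n-1$. The shift comes from the simplex of all ways to cut a loop into $n$ arcs. The classes are detected on chains whose $n$ paths have nearly equal lengths, since such chains must run close to $X$.

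\section{\bf Trajectories near a convex boundary}\label{near}

In \S\S\ref{near}--\ref{comparison} the manifold $M$ is connected and complete as a metric space, and its whole boundary $X$ is compact and nonempty. We fix a collar $X\times[0,\rho]$ on which the metric is $dr^2+g_r$, and a constant $C_0>0$ such that
\begin{equation}\label{c0}
g_0\le (1+C_0r)^2g_r\qquad\text{for } 0\le r\le\rho .
\end{equation}
A curve in the collar is written as $(z(t),r(t))$. Along a geodesic we have
\begin{equation}\label{rdd}
\ddot r=\tfrac12\,\partial_rg_r(\dot z,\dot z).
\end{equation}
At a reflection $\dot z$ is continuous and $\dot r$ changes sign.

\begin{lemma}\label{short}
There is $\ell_0>0$ such that every periodic billiard trajectory has length at least $\ell_0$. Hence, if an $n$-periodic trajectory of length at most $b$ is a $\nu$-fold iterate, then $\nu$ divides $n$ and $\nu\le b/\ell_0$.
\end{lemma}

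\begin{proof}
A trajectory of small length $\ell$ lies in the collar, over one of a fixed finite family of coordinate charts of $X$. Parametrize it by arc length. In the chart $\dot z$ is continuous, and between reflections $|\ddot z|\le C$ by the geodesic equation, with $C$ independent of the trajectory. The mean value of $\dot z$ is zero, so $|\dot z|\le C\ell$. At a maximum of $r$ we have $\dot r=0$ and therefore $g_r(\dot z,\dot z)=1$. This bounds $\ell$ from below.
\end{proof}

Lemma \ref{short} needs no convexity. From here to the end of \S\ref{comparison} we assume that $X$ is strictly convex.

\begin{lemma}\label{confine}
Fix $b>0$. Along all $n$-periodic trajectories of length at most $b$, parametrized by arc length, we have $r=O(n^{-2})$ and $\dot r=O(n^{-1})$, uniformly as $n\to\infty$. Any sequence of such trajectories with $n\to\infty$ has a subsequence converging to a nonconstant closed geodesic of $X$.
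\end{lemma}

\begin{proof}
For a unit vector $v$ over the collar put $\kappa(v)=-\Hess r(v,v)$, so that $\ddot r=-\kappa$. Choose $\rho'>0$ and $\kappa_0>0$ such that $\kappa\ge\kappa_0$ on the compact set $\mathcal K$ of unit vectors with $r\le\rho'$ and $\dot r^2\le 1/2$. The function
\[
I=\dot r^2+2r\kappa
\]
does not jump at reflections, and between reflections $\dot I=2r\dot\kappa$. On $\mathcal K$ we have $I\ge \dot r^2+2\kappa_0r$, and hence $|\dot I|\le CI$.

Some chord of the trajectory has length at most $b/n$. Since $\dot r$ vanishes at a point of this chord, $I=O(n^{-2})$ at its beginning. By Gronwall's inequality $I=O(e^{Cb}n^{-2})$ as long as the trajectory stays in $\mathcal K$. For large $n$ this estimate prevents it from leaving $\mathcal K$, which proves the first claim.

The curve $z(t)$ is of class $C^1$ and satisfies the geodesic equation of $g_0$ up to an error $O(r+|\dot r|)$. The second claim now follows from the Arzel\`a--Ascoli theorem and Lemma \ref{short}.
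\end{proof}

Next we embed $M$ in a complete manifold $W$ without boundary. The family $h_r=-\partial_rg_r$ is positive definite near $r=0$. Extend it smoothly by positive definite forms to all $r\le 0$, and put $g_r=g_0+\int_r^0h_\tau\,d\tau$ there. Let
\[
W=M\cup \big(X\times(-\infty,0]\big),
\]
with the metric $dr^2+g_r$ on the attached part. We write $d$ for the distance in $W$ and $d_X$ for the distance in $(X,g_0)$. Let $\pr$ be the projection $X\times(-\infty,\rho]\to X$. By (\ref{c0}) and the inequality $g_r\ge g_0$ for $r\le 0$, we have for $0<\eta\le\rho/2$
\begin{equation}\label{lip}
d_X(\pr y,\pr y')\le(1+2C_0\eta)\,d(y,y')
\quad\text{if } y,y'\in\{r<\eta\},\ d(y,y')\le\eta .
\end{equation}
Indeed, a shortest path from $y$ to $y'$ stays in $\{r<2\eta\}$.

For a chord we denote by $u^-$ and $u^+$ its initial and final unit tangent vectors. The superscript $\top$ denotes the component tangent to $X$.

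\begin{lemma}\label{chords}
(a) Every nonconstant geodesic segment of $W$ with both ends on $X$ is a chord of $M$.

(b) For a sequence of chords of bounded length the following are equivalent: the length tends to $0$; $|(u^-)^\top|\to1$; $|(u^+)^\top|\to 1$.
\end{lemma}

\begin{proof}
(a) By (\ref{rdd}), at any point of the segment where $r\le 0$ and $\dot r=0$ we have $\ddot r<0$. Thus $r$ has no interior local minimum with a value $\le 0$, so the open segment lies in the interior of $M$. If $\dot r$ vanished at an end, then $r$ would be negative near this end, which is impossible.

(b) The function $\dot r$ vanishes somewhere on a short chord, and $\ddot r$ is bounded. Hence the first condition implies the other two. If the lengths do not tend to $0$, then a subsequence converges to a nonconstant geodesic segment with ends on $X$. By (a) it is transversal to $X$ at both ends, so the other two conditions fail.
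\end{proof}

\section{\bf Morse theory of cyclic chains of chords}\label{morse}

Fix an integer $n\ge 2$ and a number $\beta$ with $0<\beta\le\rho n/2$. Put
\begin{equation}\label{eta}
\eta=\beta/n,\qquad \theta_0=1+2C_0\eta .
\end{equation}
Choose an integer $k\ge 2$ such that $\theta_0\beta/\sqrt k$ is smaller than each of the following: $\eta$, the injectivity radius of $X$, and the injectivity radius of $W$ at all points within distance $\beta$ of $X$.

We use the broken geodesic approximation, cf. \cite[\S16]{Mi}. Let $Y\cong X^n\times W^{n(k-1)}$ be the manifold of all configurations
\[
y=(y_{i,j}),\qquad i\in\Z/n,\quad 0\le j\le k,\qquad y_{i,j}\in W,
\]
such that $y_{i,k}=y_{i+1,0}\in X$. We write $x_i=y_{i,0}$ and define
\[
\ell_i=\Big(k\sum_{j=0}^{k-1}d(y_{i,j},y_{i,j+1})^2\Big)^{1/2},\qquad
L=\sum_i\ell_i,\qquad \Pi=\prod_i\ell_i .
\]
Clearly
\begin{equation}\label{cs}
\sum_j d(y_{i,j},y_{i,j+1})\le\ell_i,\qquad d(y_{i,j},y_{i,j+1})\le \ell_i/\sqrt k .
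\end{equation}
We work only in the open set $\{L<\beta\}$. The sets $\{L\le b\}$ with $b<\beta$ are compact, and the functions $\ell_i$ are smooth where $\Pi>0$. The group $D_n$ acts on $Y$ and preserves $L$.

Let $\gamma_i:[0,1]\to W$ be the broken geodesic with $\gamma_i(j/k)=y_{i,j}$. By the first variation formula, the gradient of $\ell_i$ has components
\begin{equation}\label{grad}
-\frac{\dot\gamma_i(0)^\top}{\ell_i},\qquad
\frac{\dot\gamma_i(\frac jk-0)-\dot\gamma_i(\frac jk+0)}{\ell_i},\qquad
\frac{\dot\gamma_i(1)^\top}{\ell_i}
\end{equation}
at $x_i$, at $y_{i,j}$ with $0<j<k$, and at $x_{i+1}$, respectively. Let $p_i$ be positive numbers. By (\ref{grad}) and Lemma \ref{chords}(a), the covector $\sum p_i\,d\ell_i$ vanishes at $y$ if and only if every $\gamma_i$ is a chord, of length $\ell_i$, and
\begin{equation}\label{snell}
p_i\,(u_i^+)^\top=p_{i+1}\,(u_{i+1}^-)^\top\qquad\text{for all } i .
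\end{equation}
Taking all $p_i=1$, we see that \emph{the critical points of $L$ in $\{L<\beta,\ \Pi>0\}$ are exactly the $n$-periodic billiard trajectories of length less than $\beta$.}

The next lemma is our substitute for Proposition 4.1 of \cite{FT}.

\begin{lemma}\label{exit}
Let $0<a<b<\beta$. If $\varepsilon>0$ is small enough, then at every point with $a\le L\le b$ and $0<\Pi\le\varepsilon$ there is a tangent vector $v$ such that $dL(v)<0$ and $d\Pi(v)<0$.
\end{lemma}

\begin{proof}
If there is no such vector at $y$, then $\mu\,dL+\mu'\,d\Pi=0$ for some $\mu,\mu'\ge0$, not both zero. This means that $\sum p_i\,d\ell_i=0$ with $p_i=\mu+\mu'\Pi/\ell_i>0$. Note that a shortest chord has the largest weight $p_i$.

Suppose that this happens along a sequence with $a\le L\le b$ and $\Pi\to0$. After a cyclic shift and a rescaling of the weights we may assume that
\[
\ell_1\to0,\qquad p_1=1,\qquad p_i\le 1\ \text{ for all } i.
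\]
Assume that $\ell_i\to 0$ and $p_i\to1$ for some $i$. By Lemma \ref{chords}(b) and (\ref{snell}),
\[
p_{i+1}\,|(u_{i+1}^-)^\top|=p_i\,|(u_i^+)^\top|\to1 .
\]
Both factors on the left are at most $1$, so both tend to $1$. By Lemma \ref{chords}(b) again, $\ell_{i+1}\to0$. By induction all $\ell_i$ tend to $0$, contradicting $L\ge a$.
\end{proof}

We denote by $\ind y$ and $\nul y$ the index and the nullity of the Hessian of $L$ at a critical point $y$.

\begin{lemma}\label{nullity}
At every critical point of $L$ we have $\nul y\le 2m+1$.
\end{lemma}

\begin{proof}
A tangent vector $\xi$ at $y$ defines broken Jacobi fields $J_i$ along the chords $\gamma_i$, with $J_i(0)$ and $J_i(1)=J_{i+1}(0)$ tangent to $X$. Suppose that $\xi$ lies in the kernel of the Hessian. Linearizing the middle expression in (\ref{grad}), we find that each $J_i$ is unbroken.

We claim that $J_i=0$ implies $J_{i+1}=0$. Put $J=J_{i+1}$ and $u(t)=\dot\gamma_{i+1}(t)/\ell_{i+1}$. We have $J(0)=0$. Since $\langle J,u\rangle$ is an affine function of $t$, the derivative of $\ell_{i+1}$ along $\xi$ equals
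\[
\dot\ell=\langle J(1),u(1)\rangle=\langle J'(0),u(0)\rangle .
\]
Hence the derivative of $\dot\gamma_{i+1}(0)/\ell_{i+1}$ along $\xi$ is $(J'(0)-\dot\ell\,u(0))/\ell_{i+1}$, and this vector is orthogonal to $u(0)$. It is also normal to $X$, by the linearized reflection law at $x_{i+1}$ and the assumption $J_i=0$. Since $u(0)$ is not tangent to $X$, the vector vanishes. Therefore $J(t)=t\,\dot\ell\,u(t)$. But $J(1)$ is tangent to $X$ and $u(1)$ is not, so $\dot\ell=0$. The claim follows.

Thus $\xi\mapsto(J_1(0),J_1'(0))$ embeds the kernel in $T_{x_1}X\oplus T_{x_1}W$.
\end{proof}

Given $0<a<b<\beta$, choose $\varepsilon$ as in Lemma \ref{exit} with $\varepsilon\le (a/2n)^n$, and put
\begin{equation}\label{pair}
A=\{L\le b\},\qquad B=\{y\in A:\ L\le a\ \text{ or }\ \Pi\le\varepsilon\}.
\end{equation}
Homology will be taken with coefficients in a field.

\begin{proposition}\label{cells}
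Let $a$ and $b$ be regular values of $L$ on $\{\Pi>0\}$. If $H_e(A,B)\ne0$, then $L$ has a critical point $y$ with $\Pi(y)>0$, $a<L(y)<b$ and
\[
\ind y\le e\le \ind y+2m+1 .
\]
\end{proposition}

\begin{proof}
The set $Z=\{a\le L\le b,\ \Pi\ge\varepsilon\}$ is compact, and $A=B\cup Z$. By the assumption and Lemma \ref{exit}, the critical points of $L$ in $Z$ form a compact subset of $Z^\circ=\{a<L<b,\ \Pi>\varepsilon\}$. We can therefore approximate $L$ in the $C^2$-topology by functions $L'$ which are Morse on $Z$ and agree with $L$ outside a fixed compact subset of $Z^\circ$. For a close approximation $a<L'<b$ on $Z^\circ$.

Using Lemma \ref{exit} and a partition of unity, choose near $Z$ a vector field $v$ which is gradient-like for $-L'$ and satisfies $d\Pi(v)<0$ on $Z\cap\{\Pi=\varepsilon\}$. A flow line can leave $Z$ only by crossing $\{L=a\}$ or $\{\Pi=\varepsilon\}$ transversally, into $B$. Hence the time at which it reaches $B$ depends continuously on the initial point. Stopping the flow at this time, we obtain a continuous semiflow on $A$ which fixes $B$.

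The usual deformation arguments \cite[\S3]{Mi} now apply to the sets $B\cup\{y\in A: L'\le c\}$. They show that, up to homotopy, $A$ is obtained from $B$ by attaching one cell for each critical point of $L'$ in $Z$, of dimension equal to its index. Thus $L'$ has a critical point of index $e$ in $Z$.

As $L'\to L$, a subsequence of these points converges to a critical point $y\in Z$ of $L$, and $y\in Z^\circ$. By continuity of the eigenvalues, $\ind y\le e\le\ind y+\nul y$. It remains to apply Lemma \ref{nullity}.
\end{proof}

\section{\bf Comparison with the loop space of the boundary}\label{comparison}

Let $\Lambda X$ be the space of continuous loops $\R/\Z\to X$ with the uniform topology. For an absolutely continuous loop put $\lambda(\gamma)=(\int_0^1|\dot\gamma|^2)^{1/2}$. This is at least the length of $\gamma$, with equality for loops of constant speed. Denote by $\Lambda^c\subset\Lambda X$ the subspace of loops with $\lambda\le c$.

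We keep the notation of \S\ref{morse}. The following is the main step of the paper.

\begin{proposition}\label{inject}
Let $0<a<b<\beta$, and let $(A,B)$ be the pair (\ref{pair}). If the map
\[
H_j(\Lambda^b,\Lambda^a)\to H_j(\Lambda^{\theta_0b},\Lambda^{\theta_0a})
\]
induced by inclusion is nonzero, then $H_{n-1+j}(A,B)\neq0$.
\end{proposition}

\begin{proof}
\emph{Step 1: cutting loops into arcs.} Let $\Sigma=\{t\in\R^n: t_i\ge0,\ \sum t_i=1\}$. For $t\in\Sigma$ put $s_i=t_1+\dots+t_{i-1}$. Define $f:\Sigma\times\Lambda^b\to Y$ by
\[
f(t,\gamma)_{i,j}=\gamma(s_i+jt_i/k).
\]
By the Cauchy--Schwarz inequality, at $f(t,\gamma)$ we have
\[
\ell_i^2\le t_i\int_{s_i}^{s_i+t_i}|\dot\gamma|^2,\qquad\text{and hence}\qquad L\le\lambda(\gamma).
\]
In particular $\ell_i=0$ if $t_i=0$. Thus $f$ is a map of pairs
\[
f:(\Sigma,\partial\Sigma)\times(\Lambda^b,\Lambda^a)\to(A,B).
\]

\emph{Step 2: chains with nearly equal sides.} Let $E=\{w\in\R^n:\sum w_i=0\}$, and let $O\subset E$ be the open convex set given by $|w_i|<a/2n$ for all $i$. Define
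\[
w:A\to E,\qquad w_i=\ell_i-L/n ,
\]
and put
\[
B'=\{y\in A:\ L\le a\ \text{ or }\ w(y)\notin O\}.
\]
If $y\in A\setminus B'$, then all $\ell_i>a/2n$, so $\Pi>\varepsilon$. Hence $B\subset B'$.

Let $U\subset A$ be the open subset of configurations all of whose points lie in $\{r<\eta\}$. It contains the image of $f$. It also contains $w^{-1}(\overline O)$. Indeed, on this set $\ell_i\le(b+a/2)/n<2\eta$, and by (\ref{cs}) each $y_{i,j}$ is within distance $\ell_i/2$ of $x_i$ or of $x_{i+1}$. Thus the closed set $A\setminus U$ lies in the interior of $B'$ in $A$. By excision,
\[
H_*(U,U\cap B')\cong H_*(A,B').
\]

For $y\in U$, project all the points $y_{i,j}$ to $X$, and join consecutive projections by shortest geodesics of $X$. These are unique by (\ref{lip}), (\ref{cs}) and the choice of $k$. Let $\pi(y)$ be the resulting closed polygon, parametrized with constant speed and starting at $x_1$. The map $\pi:U\to\Lambda X$ is continuous, and $\lambda(\pi(y))\le\theta_0L(y)$ by (\ref{lip}) and (\ref{cs}). We obtain a map of pairs
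\[
G=(w,\pi):(U,U\cap B')\to (E,E\setminus O)\times(\Lambda^{\theta_0b},\Lambda^{\theta_0a}).
\]
The homomorphism $(G\circ f)_*$ factors as $f_*$ followed by
\[
H_*(A,B)\to H_*(A,B')\cong H_*(U,U\cap B')\xrightarrow{\ G_*\ }
H_*\big((E,E\setminus O)\times(\Lambda^{\theta_0b},\Lambda^{\theta_0a})\big).
\]
It suffices to show that $(G\circ f)_*$ is nonzero in degree $n-1+j$.

\emph{Step 3: the composition.} Define $\varphi:\Sigma\to E$ by $\varphi_i(t)=a(t_i-1/n)$. It maps $\Sigma$ homeomorphically onto a simplex containing $\overline O$ in its interior. We claim that $G\circ f$ is homotopic, as a map of pairs, to $(t,\gamma)\mapsto(\varphi(t),\gamma)$.

First deform $w\circ f$ linearly to $\varphi$, keeping the second component $\pi\circ f$ fixed. At a point where $L\circ f\le a$, the second component lies in $\Lambda^{\theta_0a}$. This covers $\Sigma\times\Lambda^a$. At a point where $t_i=0$ and $L\circ f>a$, the $i$-th coordinates of both $w\circ f$ and $\varphi$ are at most $-a/n$, so the deformation avoids $O$. Hence this is a homotopy of maps of pairs.

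It remains to join $\gamma$ to $\pi(f(t,\gamma))$ inside $\Lambda^{\lambda(\gamma)}$, continuously in $(t,\gamma)$. The times $s_i+jt_i/k$ cut $\gamma$ into $nk$ arcs. Each has length at most $b/\sqrt k$, which is less than the injectivity radius of $X$. For $\sigma\in[0,1]$, replace the part of each arc traversed during the initial fraction $\sigma$ of its time interval by the shortest geodesic with the same ends. This does not increase $\lambda$. At $\sigma=1$ we obtain a geodesic polygon, with side lengths $d_\nu$ and time steps $\tau_\nu$, for which
\[
\lambda^2=\sum_\nu d_\nu^2/\tau_\nu .
\]
Terms with $d_\nu=0$ are omitted. Now move the vector $(\tau_\nu)$ linearly to the one proportional to $(d_\nu)$; a constant polygon is left unchanged. The sum above is convex in $(\tau_\nu)$ and is minimal at the end of this path. So $\lambda$ does not increase, and we arrive at $\pi(f(t,\gamma))$. Both deformations are continuous in the uniform topology, also where some time steps or sides vanish, because the loops in $\Lambda^b$ are equicontinuous. This proves the claim.

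Let $\alpha\in H_j(\Lambda^b,\Lambda^a)$ have nonzero image $\alpha'\in H_j(\Lambda^{\theta_0b},\Lambda^{\theta_0a})$. By the claim,
\[
(G\circ f)_*([\Sigma]\times\alpha)=\varphi_*[\Sigma]\times\alpha' .
\]
The class $\varphi_*[\Sigma]$ generates $H_{n-1}(E,E\setminus O)$, and cross product with it is the suspension isomorphism. Hence the right hand side is nonzero.
\end{proof}

\begin{theorem}\label{shadow}
Let $n\ge2$, $0<a<b<\beta\le\rho n/2$, and $\theta=1+3C_0\beta/n$. Suppose that the map
\[
H_j(\Lambda^b,\Lambda^a)\to H_j(\Lambda^{\theta b},\Lambda^{\theta a})
\]
is nonzero for some field of coefficients. Then there is an $n$-periodic billiard trajectory $y$ whose length lies in $(a,\beta)$. Its index, in the manifold $Y$ chosen for $n$ and $\beta$, satisfies
\[
\ind y\le n-1+j\le\ind y+2m+1 .
\]
\end{theorem}

\begin{proof}
We have $\theta>\theta_0$. By Sard's theorem there are regular values $a'\in(a,b)$ and $b'\in(b,\beta)$ of $L$ such that $\theta_0a'\le\theta a$ and $\theta_0b'\le\theta b$. The given map factors through
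\[
H_j(\Lambda^{b'},\Lambda^{a'})\to H_j(\Lambda^{\theta_0b'},\Lambda^{\theta_0a'}),
\]
which is therefore nonzero. Apply Propositions \ref{inject} and \ref{cells} to $a'$ and $b'$.
\end{proof}

\section{\bf Proof of Theorem \ref{main}}

We recall the standard Morse theory of closed geodesics on a closed Riemannian manifold $X$, cf. \cite{Bo}, \cite[\S16]{Mi}. Let $S\subset(0,\infty)$ be the set of lengths of closed geodesics, iterates included. Given $c$, let $h$ be a large integer. Then $\Lambda^c$ deformation retracts, without increasing $\lambda$, onto the space of geodesic polygons with $h$ equal time steps, that is, onto
\begin{equation}\label{polygons}
\Big\{(z_1,\dots,z_h)\in X^h:\ h\sum_{i\in\Z/h} d_X(z_i,z_{i+1})^2\le c^2\Big\}.
\end{equation}
This has the following consequences.
\begin{itemize}
\item[(a)] The set $S$ is closed and has measure zero. For $c\notin S$ the space (\ref{polygons}) is a compact smooth manifold with boundary.
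\item[(b)] If $[c,c']\subset(0,\infty)$ misses $S$, then the inclusion $\Lambda^c\subset\Lambda^{c'}$ is a homotopy equivalence.
\item[(c)] For small $a>0$, the inclusion $X\subset\Lambda^a$ of the constant loops is a homotopy equivalence.
\item[(d)] $H_*(\Lambda X)$ is the direct limit of $H_*(\Lambda^c)$ as $c\to\infty$.
\end{itemize}

The next lemma combines the Lyusternik--Fet argument with Smith theory. The use of the cyclic symmetry of iterated loops is familiar from the theory of closed geodesics, cf. \cite{H}.

\begin{lemma}\label{windows}
Let $X$ be a closed Riemannian manifold of positive dimension. There exist a prime $q$ and numbers $0<a<b<qa$ such that for every $i\ge0$
\[
q^ia\notin S,\qquad q^ib\notin S,\qquad H_*(\Lambda^{q^ib},\Lambda^{q^ia};\F_q)\ne0 .
\]
\end{lemma}

\begin{proof}
First we check that $H_*(\Lambda X,X;\F_q)\ne0$ for some prime $q$. We may assume here that $X$ is connected. If $\pi_1(X)\ne1$, then $H_0(\Lambda X,X;\F_q)\ne0$ for every $q$. Otherwise let $\pi_{j+1}(X)$ be the first nonzero homotopy group. The constant loops form a section of the evaluation fibration $\Lambda X\to X$. So the Hurewicz theorem gives $H_j(\Lambda X,X;\Z)\cong\pi_{j+1}(X)$. This group is nonzero and finitely generated, and a suitable $q$ exists.

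The set $S'=\bigcup_{i\ge0}q^{-i}S$ has measure zero. By (c) and (d) there are positive numbers $a_0<b_0$ outside $S'$ with $H_*(\Lambda^{b_0},\Lambda^{a_0};\F_q)\ne0$. Subdivide $[a_0,b_0]$ by points outside $S'$ so that the ratios of consecutive points are less than $q$. By the exact sequences of triples, some consecutive points $a<b$ satisfy $H_*(\Lambda^b,\Lambda^a;\F_q)\ne0$.

Now represent the pair $(\Lambda^{qb},\Lambda^{qa})$ by the manifolds (\ref{polygons}) with $qh$ vertices, $h$ large. The group $\Z/q$ acts smoothly on this pair, shifting the indices by $h$. The fixed points are the $q$-fold iterates, and they form the pair of manifolds (\ref{polygons}) with $h$ vertices which represents $(\Lambda^b,\Lambda^a)$. The Smith inequality \cite[Chapter III]{Br} states that the total $\F_q$-homology of the pair of fixed sets has dimension at most that of the original pair. Hence $H_*(\Lambda^{qb},\Lambda^{qa};\F_q)\ne0$. The lemma follows by induction on $i$.
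\end{proof}

Fix $q,a,b$ as in Lemma \ref{windows}, and a number $b'$ with $b<b'<qa$. The intervals
\[
I_i=[q^ia,\,q^ib'],\qquad i=0,1,2,\dots,
\]
are pairwise disjoint and depend only on $(X,g_0)$.

\begin{corollary}\label{levels}
Let $M$ be connected and complete, with compact strictly convex boundary $X$, and let $s\ge1$. There is $n_0$, depending only on $s$, $(X,g_0)$, $\rho$ and $C_0$, with the following property. For every $n\ge n_0$ and every $i<s$ there is an $n$-periodic billiard trajectory with length in $I_i$.
\end{corollary}

\begin{proof}
By (a) and (b), for $\theta>1$ close to $1$ the map
\[
H_*(\Lambda^{q^ib},\Lambda^{q^ia};\F_q)\to H_*(\Lambda^{\theta q^ib},\Lambda^{\theta q^ia};\F_q)
\]
is an isomorphism. It is nonzero by Lemma \ref{windows}. Apply Theorem \ref{shadow} to the levels $q^ia$ and $q^ib$, with $\beta=q^ib'$. This is possible as soon as $\beta\le\rho n/2$ and $3C_0\beta/n$ is small enough.
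\end{proof}

Now let $M$ and $X$ be as in Theorem \ref{main}. Choose a collar $X\times[0,\rho]$ in $M$, and extend its metric to a complete metric on $M'=X\times[0,\infty)$. By Corollary \ref{levels}, for all large $n$ the manifold $M'$ has $s$ trajectories of period $n$, with distinct lengths not exceeding $q^sa$. By Lemma \ref{confine}, for large $n$ they lie in $\{r<\rho\}$. So they are billiard trajectories in $M$.

Let $Q$ be the product of all primes not exceeding $q^sa/\ell_0$, where $\ell_0$ is given by Lemma \ref{short} for $M'$. If $n$ is coprime to $Q$, then by that lemma none of these trajectories is an iterate. This proves the second assertion of Theorem \ref{main}, and the first follows from it.
\qed

\section{\bf Proof of Theorem \ref{growth}}

We may assume that $M$ is connected. Let $X=\partial M$, and let $X_0$ be a simply connected component. We use two known facts about $\Lambda X_0$.

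The first is due to D. Sullivan, see \cite{VS}: \emph{there is an infinite arithmetic progression $\mathcal J$ such that $H_j(\Lambda X_0;\Q)\ne0$ for all $j\in \mathcal J$.} We recall the argument. In the minimal model of $X_0$ let $v$ be an odd generator of least degree, and let $v_1,\dots,v_e$ be the generators of smaller degree, which are all even. The model of $\Lambda X_0$ has additional generators $\bar v,\bar v_i,\dots$, of degree one less. The elements $\bar v_1\cdots\bar v_e\,\bar v^{\,i}$ are cocycles. They are not exact, since the image of the differential lies in the ideal spanned by multiples of the unbarred generators.

The second is due to M. Gromov \cite{G1}, \cite[\S7.3]{G2}: \emph{there is $C_1>0$ such that every class in $H_j(\Lambda X_0)$, $j\ge1$, is represented by a cycle of loops of length at most $C_1j$.} Inscribing fine geodesic polygons and parametrizing them with constant speed, we may move such a cycle into $\Lambda^{C_1j}$.

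Fix $\delta>0$ with $\delta\le\rho/2$, $3C_0\delta\le1$ and $\delta\le\ell_0$. Fix $a>0$ so small that $X\subset\Lambda^{2a}$ is a homotopy equivalence. For large $n$ put
\[
\beta=\delta n,\qquad b=\beta/2 .
\]
Then $a<b$, and $\theta\le 2$ in Theorem \ref{shadow}. Consider the degrees
\begin{equation}\label{degrees}
j\in \mathcal J,\qquad m<j\le\delta n/2C_1 .
\end{equation}
Since $j>m=\dim X$, the map $H_j(\Lambda X;\Q)\to H_j(\Lambda X,\Lambda^{2a};\Q)$ is injective. By the two facts above, $H_j(\Lambda^b;\Q)$ contains a class with nonzero image in $H_j(\Lambda X,\Lambda^{2a};\Q)$. Hence the hypothesis of Theorem \ref{shadow} holds in every degree (\ref{degrees}).

For each such $j$ we obtain an $n$-periodic trajectory of length less than $\delta n$, with index between $n+j-2m-2$ and $n+j-1$. All these indices are computed in the same manifold $Y$, and the index is constant on $D_n$-orbits. So one orbit can serve at most $2m+2$ values of $j$; this way of counting goes back to Gromoll and Meyer \cite{GM}. The number of degrees (\ref{degrees}) grows linearly in $n$. This proves statement (I).

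Let $n=p$ be prime. An iterated $p$-periodic trajectory is a $p$-fold iterate, and by Lemma \ref{short} its length is at least $p\ell_0\ge\delta p$. Hence the trajectories just constructed have minimal period $p$. This proves (II).

Summing (II) over the primes between $N/2$ and $N$ gives the first inequality in (III), with a smaller constant. For the second, suppose that $P(N)\le c_1N^2$ for all large $N$. Let $P_i$ be the number of trajectories of minimal period $i$. Summation by parts gives $\sum_{i\le N}P_i/i\le 2c_1N+O(1)$. The total number of $D_n$-orbits of $n$-periodic trajectories with $n\le N$ is therefore
\[
\sum_{i\le N}P_i\,[N/i]\le 2c_1N^2+O(N).
\]
By (I) it is at least $cN^2/2-O(N)$. Hence $c_1\ge c/4$, which completes the proof of (III).
\qed

\section{\bf Proof of Theorem \ref{weak}}

We may assume that $M$ is connected. Choose a smooth function $\chi$ on $[0,\rho]$ which equals $r$ near $0$ and vanishes near $\rho$. For small $\epsilon>0$ replace the metric on the collar by
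\[
dr^2+(1-\epsilon\chi(r))\,g_r .
\]
The boundary becomes strictly convex, its metric $g_0$ is unchanged, and (\ref{c0}) holds with a constant independent of $\epsilon$. Therefore the number $n_0$ in Corollary \ref{levels} does not depend on $\epsilon$.

Fix $n\ge n_0$ and $i<s$. For each $\epsilon$ take an $n$-periodic trajectory of the modified metric with length in $I_i$. Along a sequence $\epsilon\to0$, the initial points, the initial unit vectors and the lengths of its $n$ chords converge. We obtain a cyclic chain of $n$ geodesic segments of the original metric, with total length in $I_i$. The segments lie in $M$, have their ends on $X$, and obey the reflection law. Some of them may have length zero. For such a segment $u^-=u^+$, and this vector is tangent to $X$, being a limit both of inward and of outward vectors.

We claim that a geodesic segment in $M$ which is tangent to $X$ at one point lies in $X$. Indeed, by (\ref{rdd}) and convexity, $\ddot r\le Cr$ near the point of tangency. Moreover $r\ge 0$, and $r=\dot r=0$ at that point. Gronwall's inequality gives $r=0$ nearby. So the set of points of tangency is open and closed in the segment, as claimed.

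Thus each of the $n$ segments either is a chord, or lies in $X$ and has both $u^-$ and $u^+$ tangent to $X$. By the reflection law, consecutive segments are of the same kind. If all are of the second kind, then the final vector of each segment equals the initial vector of the next. The chain is then a closed geodesic of $M$ of positive length lying in $X$, which is excluded. Hence the chain is an $n$-periodic billiard trajectory with length in $I_i$.

The intervals $I_0,\dots,I_{s-1}$ are disjoint, so we have found $s$ distinct trajectories of period $n$, of length at most $q^sa$. By Lemma \ref{short} they have minimal period $n$ whenever $n$ has no prime factor less than or equal to $q^sa/\ell_0$.
\qed

\end{document}
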